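\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caP}{\mathcal P}
\newcommand{\caR}{\mathcal R}
\newcommand{\caS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nsub}[1]{\stackrel{#1}{\subset}}

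\title{Classification of finite symmetries of two-dimensional\\ quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the actions of a finite group $G$ on two-dimensional spin systems in which each group element acts as a finite-time evolution with superpolynomially decaying interactions. Two actions are identified if they become conjugate after adding ancillas of bounded dimension on which $G$ acts on-site. The classes form the group $H^2(G,\Q_+)\times H^4(G,U(1))$. In particular, an action can be made on-site exactly when two cohomology classes vanish. For actions by finite-depth circuits this proves a conjecture of Kawagoe and Shirley. We also show that tails can always be removed: after adding a sparse lattice of $G$-valued spins, every such action is conjugate to a strictly local one.
\end{abstract}

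\tableofcontents

\section{Introduction}

An internal symmetry of a lattice system need not act on each site separately. Symmetries that couple nearby sites occur, for instance, on the boundaries of symmetry protected topological phases. One would like to know when such a symmetry is merely an on-site symmetry written in an entangled basis, since it can then be gauged and is compatible with a trivial ground state.

On a chain, Else and Nayak \cite{EN} found an obstruction in $H^3(G,U(1))$, and Kapustin and Sopenko \cite{KS} extended it to automorphisms with tails. For strictly local actions of a finite group it is a complete invariant, as was shown by Seifnashri and Shirley \cite{SS} and by Bols, De Roeck, De Wilde and Carvalho \cite{BDDC}.

In two dimensions, an action by finite-depth circuits has an anomaly in $H^4(G,U(1))$ \cite{KX1,KaSh}. It also has an index in $H^2(G,\Q_+)$, where $\Q_+$ is the multiplicative group of positive rationals. This second index obstructs an on-site form even when there is an invariant product state \cite{SZJL,TLE}. Kawagoe and Shirley conjectured that actions with the same two indices are equivalent \cite{KaSh}. Homotopical obstruction theories have since been developed in \cite{CGT,JY,KX2}, and Kapustin and Xu proved that the two indices detect the vanishing of their homotopical anomaly \cite{KX2}. To our knowledge the conjecture itself, which asks for a conjugating circuit, has remained open.

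Strict locality is moreover not a robust assumption. It is generally destroyed when one conjugates by the evolution of a local Hamiltonian. The theory is expected to extend to symmetries with tails \cite{CGT}, but the approximation of quasi-local automorphisms by quantum cellular automata (QCAs) that is available on chains \cite{RWW1,RWW2} is not known in the plane.

This article proves the conjecture, and proves the same classification for symmetries with tails. The strategy comes from Bols's classification of equivariant automorphisms of chains \cite{Bols}, which builds on \cite{RWW1}. One classifies strictly local objects with the help of ancillas in the regular representation, uses near inclusions to approximate a quasi-local object by a strictly local one compatibly with $G$, and removes the error on a geometric sequence of length scales. In \cite{Bols} the symmetry is fixed and on-site. Here it is the object being approximated, so the approximation has to satisfy the group law exactly. We achieve this by letting the local dimensions depend on a configuration of $G$-valued spins.

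Several other ingredients are borrowed. Disentanglers controlled by $G$-valued spins appear in \cite{SS,BDDC}, and in the discussion of gauging in \cite{SZJL}. The complex of Section \ref{sec:chains} is a version of the descent of \cite{EN}, in a form similar to \cite{KSNoether}. Cutting a QCA along the edges of a cellulation is the method of \cite{FH}, and the stability of such cuts is a theorem of Ranard, Walter and Witteveen \cite{RWW2}. The iteration in Appendix \ref{app:rigidity} is a lattice analogue of the averaging arguments of \cite{GK,Kazhdan}.

Section \ref{sec:setup} contains the definitions and results, and Section \ref{sec:prelim} the perturbation theory that we need. In Section \ref{sec:standard} we study a class of strictly local actions, called standard. Section \ref{sec:quasi} shows that every symmetry is equivalent to a standard action and that the index of the latter cannot be changed by a quasi-local conjugation. It ends with a comparison to the known indices. The two appendices treat phase automorphisms and the local rigidity of group actions.

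\section{Setup and main results}\label{sec:setup}

\subsection{Spin systems}

We give $\Z^2$ the maximum distance and write $X^{(r)}$ for the set of sites within distance $r$ of $X$. A \emph{spin system} $\caA$ is the infinite $C^*$-tensor product of full matrix algebras $\caA_x$, $x\in\Z^2$, of uniformly bounded size. Size one is allowed. The subalgebra belonging to $X\subset\Z^2$ is $\caA_X$. Spin systems are stacked by taking tensor products site by site.

For subalgebras $\caM,\caN$ we write $\caM\nsub{\ep}\caN$ if each $a\in\caM$ is within $\ep\norm a$ of an element of $\caN$.

\subsection{Circuits, quasi-local isomorphisms and Hamiltonian evolutions}

\begin{definition}
A $*$-isomorphism $\gamma:\caA\to\caB$ of spin systems has \emph{$f$-tails} if
\[
\gamma(\caA_X)\nsub{|X|f(r)}\caB_{X^{(r)}},\qquad \gamma^{-1}(\caB_X)\nsub{|X|f(r)}\caA_{X^{(r)}}
\]
for all finite $X$ and all $r$. It is \emph{quasi-local} if this holds with $f(r)=O(r^{-\infty})$, and it has \emph{range} $R$ if this holds with $f(r)=0$ for $r\ge R$. A \emph{QCA} is an automorphism of finite range.
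\end{definition}

A \emph{circuit} is a finite composition of layers. Each layer conjugates by unitaries on the blocks of a partition of $\Z^2$ into sets of bounded diameter.

A \emph{Hamiltonian evolution} is the value at $t=1$ of the solution of
\[
\tfrac{d}{dt}\tau_t(a)=\tau_t\Big(i\sum_x[h_x(t),a]\Big),\qquad \tau_0=\id .
\]
Here the $h_x(t)$ are self-adjoint, norm continuous in $t$, uniformly bounded, and within $O(r^{-\infty})$ of $\caA_{x^{(r)}}$ uniformly in $x$ and $t$. By Lieb--Robinson bounds $\tau_t$ is strongly continuous and quasi-local, with tails that depend only on these bounds \cite{NSY,KSNoether}. Hamiltonian evolutions form a group that contains the circuits, and conjugation by a quasi-local isomorphism takes Hamiltonian evolutions to Hamiltonian evolutions.

\subsection{Symmetries and stable equivalence}

Throughout, $G$ is a finite group with unit $1$.

\begin{definition}
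An \emph{action} is a homomorphism $g\mapsto\alpha_g$ from $G$ to the quasi-local automorphisms of a spin system. It is a \emph{symmetry} if each $\alpha_g$ is a Hamiltonian evolution, and a \emph{circuit symmetry} if each $\alpha_g$ is a circuit. It is \emph{on-site} if $\alpha_g=\bigotimes_x\Ad_{u_x(g)}$ for unitary representations $u_x$ of $G$.
\end{definition}

No relation between the Hamiltonians for different $g$ is assumed, and no translation invariance.

A \emph{spin set} is a set $V$ with a position map $V\to\Z^2$ whose fibres have bounded size and whose image comes within a bounded distance of every site. Placing $\ell^2(G)$ at the position of each $v\in V$ gives a spin system $\caS_V$. Left multiplication on all spins is an on-site action, denoted $\lambda^V$ or $\lambda$.

\begin{definition}
Actions $\alpha,\beta$ are \emph{stably equivalent} if there are on-site actions $\rho,\rho'$ and a quasi-local isomorphism $\gamma$ with $\gamma(\alpha_g\otimes\rho_g)\gamma^{-1}=\beta_g\otimes\rho'_g$ for all $g$. They are \emph{strictly} stably equivalent if $\gamma$ can be chosen of finite range.
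\end{definition}

Both are equivalence relations compatible with stacking. The swap argument of \cite{ANW,GNVW} shows that a smaller class of conjugations gives the same relations.

\begin{lemma}\label{lem:swap}
After enlarging $\rho$ and $\rho'$, the isomorphism $\gamma$ can be taken to be a Hamiltonian evolution, and a circuit in the strict case.
\end{lemma}

\begin{proof}
Let $\gamma:\caA\to\caB$ conjugate $\tilde\alpha$ to $\tilde\beta$. The automorphism $a\otimes b\mapsto\gamma^{-1}(b)\otimes\gamma(a)$ of $\caA\otimes\caB$ conjugates $\tilde\alpha\otimes\id$ to $\id\otimes\tilde\beta$. It is the conjugate by $\id\otimes\gamma$ of the site-wise swap of $\caA\otimes\caA$, so it is a Hamiltonian evolution. If $\gamma$ has finite range, it is a product of commuting gates of bounded diameter, one for each site, hence a circuit.
\end{proof}

\subsection{Classification result}

\begin{theorem}\label{thm:main}
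There is an index
\[
\ind(\alpha)=(\nu(\alpha),\omega(\alpha))\in H^2(G,\Q_+)\times H^4(G,U(1)),
\]
defined for every symmetry $\alpha$ of a two-dimensional spin system, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Two symmetries are stably equivalent if and only if they have the same index.
\item Two circuit symmetries with the same index are strictly stably equivalent.
\item $\ind(\alpha\otimes\beta)=\ind(\alpha)\ind(\beta)$, and on-site actions have trivial index.
\item Every value of the index is taken by a circuit symmetry.
\end{enumerate}
Moreover, for every symmetry $\alpha$ there are a square sublattice $F\subset\Z^2$ and a Hamiltonian evolution $\tau$ such that $\tau(\alpha_g\otimes\lambda^F_g)\tau^{-1}$ is a QCA for every $g$.
\end{theorem}

The proof is completed in Section \ref{sec:completeness}. In Section \ref{sec:relation} we deduce the conjecture of \cite{KaSh}.

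\begin{corollary}\label{cor:conj}
Two circuit symmetries with the same $H^2(G,\Q_+)$ and $H^4(G,U(1))$ indices in the sense of \cite{KaSh,SZJL} are conjugate by a circuit after stacking with on-site actions.
\end{corollary}

We do not decide whether every action becomes a symmetry after adding inert ancillas. By Lemma \ref{lem:swap}, this is true of every action that is stably equivalent to an on-site one. Thus an arbitrary action $\alpha$ is stably on-site if and only if some $\alpha\otimes\id$ is a symmetry with trivial index.

\section{Operator algebraic preliminaries}\label{sec:prelim}

\subsection{Near inclusions}

Let $\caM,\caN,\caM_1,\dots,\caM_n$ be unital full matrix subalgebras of a spin system, with the $\caM_i$ mutually commuting. The following hold with universal constants; see \cite{Christensen}, \cite[Section 2.3]{RWW1} and \cite[Appendix B]{Bols}.
\begin{enumerate}[label=(N\arabic*)]
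\item If $\caM\nsub{\ep}\caN$ and $\ep$ is small enough, there is a unital $*$-homomorphism $\caM\to\caN$ within $O(\ep)$ of the inclusion of $\caM$.
\item If $\caM_i\nsub{\ep}\caN$ for all $i$, then $\bigotimes_i\caM_i\nsub{O(n\ep)}\caN$.
\item Two unital $*$-homomorphisms on $\bigotimes_i\caM_i$ that differ by at most $\ep$ on each $\caM_i$ differ by $O(n\ep)$.
\end{enumerate}
We also use \emph{twirling}: if $\norm{[a,u]}\le\ep$ for all unitaries $u$ of a finite-dimensional algebra, then $\int uau^*\,du$ commutes with that algebra and is within $\ep$ of $a$.

The next result is deeper. Its proof uses Kitaev's theorem on approximate $C^*$-algebras.

\begin{theorem}[{\cite[Theorem 5.1]{RWW2}}]\label{thm:rww}
Let $\caA_{-2},\dots,\caA_5$ be full matrix algebras and let $\phi:\caA_{[-1,4]}\to\caA_{[-2,5]}$ be a unital $*$-homomorphism. Suppose that $\phi(\caA_{[n,n+1]})\nsub{\ep}\caA_{[n-1,n+2]}$ for $n=-1,1,3$, that $\caA_{[0,1]}\nsub{\ep}\phi(\caA_{[-1,2]})$, and that $\caA_{[2,3]}\nsub{\ep}\phi(\caA_{[1,4]})$. Then $\caA_{[1,2]}$ is generated by commuting subalgebras $\caL,\caR$ with $\phi(\caL)\nsub{O(\ep)}\caA_{[0,1]}$ and $\phi(\caR)\nsub{O(\ep)}\caA_{[2,3]}$. The constants are universal.
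\end{theorem}

\subsection{Coarse graining}

An isomorphism $\gamma:\caA\to\caB$ is \emph{$(\ep,R)$-local} if $\gamma(\caA_x)\nsub{\ep}\caB_{x^{(R)}}$ for all $x$, and likewise for $\gamma^{-1}$. If the squares of side $L$ are regarded as single sites, an isomorphism with $f$-tails becomes $(L^2f(L),1)$-local.

In estimates, constants may depend on $G$ and on the ranges involved, but \emph{never on local dimensions or on position}. The number $\ep$ is assumed to be below such a constant, and $\ep=0$ is allowed. We write $\caM\lesssim\caN$ for $\caM\nsub{O(\ep)}\caN$. We write $\gamma\approx\gamma'$ \emph{on $X$} if $\norm{(\gamma-\gamma')|_{\caA_x}}=O(\ep)$ for all $x\in X$, and omit $X$ when it is $\Z^2$. If the targets differ, this means that both restrictions are close to one map into a local algebra on which the targets coincide.

By (N2) and (N3), such single-site estimates extend to sets of bounded size. Consequently ranges add under composition, and $\approx$ is preserved by composition and inversion of $(O(\ep),R)$-local isomorphisms. We use this without comment.

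The following approximation is well known; compare \cite{HHKL}.

\begin{lemma}\label{lem:trotter}
After coarse graining at scale $L$, a Hamiltonian evolution differs on each site by $O(L^{-\infty})$ from a circuit of nine layers with gates on $3\times3$ squares.
\end{lemma}

\begin{proof}
Colour the $L$-squares periodically with nine colours. Let $\tau^i_t$ be generated by the $h_x$ with $x$ in the first $i$ colours. Then $\tau^i_t(\tau^{i-1}_t)^{-1}$ is generated by the terms $\tau^{i-1}_t(h_x(t))$ with $x$ of colour $i$, whose tails are bounded uniformly in $L$. Replace each term by its normalized partial trace onto $x^{(L)}$. The new evolution is a single layer of the required kind. The difference of the two generators has commutator $O(L^{-\infty})\norm a$ with any $a$ supported on one gate. Duhamel's formula gives the same bound for the difference of the evolutions. Now compose the nine layers.
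\end{proof}

\subsection{Cuts}\label{sec:cuts}

Fix an integer $R\ge1$ and put $M=24R$. The square grid with vertex set $F=M\Z^2$ divides $\Z^2$ into \emph{faces} $p+[0,M)^2$, which we label by $p\in F$. The \emph{network} is the set of sites within distance $R$ of a grid line. For the grid edge $e$ from $p$ to $p+Mu$, with $u$ a coordinate vector, put
\[
e_i=\{p+au+bu^\perp:(10+i)R\le a<(11+i)R,\ |b|\le R\},\qquad -2\le i\le5,
\]
and $e_{[i,j]}=e_i\cup\dots\cup e_j$. Removing all $e_{[1,2]}$ from the network leaves one cross $K_p$ around each vertex $p$.

A \emph{cut} at $e$ is a factorization $\caA_{e_{[1,2]}}=\caL\otimes\caR$ into commuting full matrix algebras. The \emph{straight cut} is $\caA_{e_1}\otimes\caA_{e_2}$. Given cuts $\kappa=(\kappa_e)$, let $\caP_p(\kappa)$ be generated by $\caA_{K_p}$, the factors $\caL$ of the two edges leaving $p$, and the factors $\caR$ of the two edges entering $p$. The algebra of the network is the tensor product of the $\caP_p(\kappa)$.

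\begin{definition}
Let $\caA,\caB$ coincide off the network and on all the sets $e_i$. A \emph{network map} is an $(O(\ep),R)$-local isomorphism $\Delta:\caA\to\caB$ with $\Delta\approx\id$ off the network. It \emph{carries} the cut $\caL\otimes\caR$ at $e$ to the cut $\caL'\otimes\caR'$ if, up to $O(\ep)$ on unit balls,
\[
[\Delta(\caA_{e_0}\otimes\caL),\ \caR'\otimes\caB_{e_3}]=0,\qquad
[\Delta(\caR\otimes\caA_{e_3}),\ \caB_{e_0}\otimes\caL']=0 .
\]
\end{definition}

This property is unaffected if $\Delta$ is replaced by a network map $\Delta'$ with $\Delta'\approx\Delta$ on $e_{[0,3]}$.

\begin{lemma}\label{lem:cuts}
Let $\Delta,\Delta'$ be network maps.
\begin{enumerate}[label=(\roman*)]
\item If $\Delta$ carries $\kappa_e$ to $\kappa'_e$, then $\Delta^{-1}$ carries $\kappa'_e$ to $\kappa_e$. If also $\Delta'$ carries $\kappa'_e$ to $\kappa''_e$ and $\Delta'\Delta$ is a network map, then $\Delta'\Delta$ carries $\kappa_e$ to $\kappa''_e$.
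\item At each edge, $\Delta$ carries some cut to the straight cut, and it carries the straight cut to some cut.
\item If $\Delta$ carries $\kappa_e$ to $\kappa'_e$ for the four edges at $p$, then $\Delta|_{\caP_p(\kappa)}$ is within $O(\ep)$ of an isomorphism onto $\caP_p(\kappa')$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ is in the network and $y$ is not, then $\Delta(\caA_x)$ nearly commutes with $\caB_y$. Twirling shows that $\Delta(\caA_x)$ is nearly supported on the network sites within distance $R$ of $x$. The same holds for $\Delta^{-1}$, which is also a network map. In particular $\Delta(\caA_{e_i})\lesssim\caB_{e_{[i-1,i+1]}}$ for $-1\le i\le4$. If $\Delta$ carries $\caL\otimes\caR$ to $\caL'\otimes\caR'$, one more twirl gives
\begin{equation}\label{eq:carry}
\Delta(\caA_{e_0}\otimes\caL)\lesssim\caB_{e_{[-1,0]}}\otimes\caL',\qquad
\Delta(\caR\otimes\caA_{e_3})\lesssim\caR'\otimes\caB_{e_{[3,4]}} .
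\end{equation}

(i) The first claim follows by applying $\Delta^{-1}$ to the two commutators. For the second, apply \eqref{eq:carry} to $\Delta$ and to $\Delta'^{-1}$, and note that the two right-hand sides in \eqref{eq:carry} commute.

(ii) By (N1), $\Delta$ is close on $\caA_{e_{[-1,4]}}$ to a homomorphism into $\caB_{e_{[-2,5]}}=\caA_{e_{[-2,5]}}$. The first paragraph verifies the hypotheses of Theorem \ref{thm:rww} for it. The resulting $\caL,\caR$ are factors, because they commute and generate a factor. This cut is carried to the straight one. For the other claim use $\Delta^{-1}$.

(iii) A site of $K_p$ outside the sets $e_0,e_3$ is mapped nearly into $\caB_{K_p}$. Together with \eqref{eq:carry} and (N2) this gives $\Delta(\caP_p(\kappa))\lesssim\caP_p(\kappa')$, and (N1) gives an embedding close to $\Delta$. The same argument for $\Delta^{-1}$ shows that the dimensions agree.
\end{proof}

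\section{Classification of standard actions}\label{sec:standard}

There are no approximations in this section.

\subsection{Controlled systems}

Fix a spin set $V$. The group acts on configurations $s\in G^V$ by left multiplication, and on functions by $(g\phi)(s)=\phi(g^{-1}s)$. The configuration with all spins equal to $1$ is $\one$. For $Y\subset V$, the configuration $s^Y$ equals $s$ on $Y$ and $1$ elsewhere. A collection of functions of $s$, indexed by sites or by bounded subsets of the plane, is \emph{local} if for some $r$ each function depends only on the spins within distance $r$ of its index.

A \emph{family} is a local, uniformly bounded collection $d=(d_x(s))$ of positive integers. For each $s$ it defines a spin system $\caA^{d(s)}$. On the Hilbert space
\[
\bigoplus_{s\in G^V}\ \bigotimes_x\C^{d_x(s)},
\]
with infinite products taken along the first basis vectors, consider the operators
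\begin{equation}\label{eq:elementary}
|\sigma'\rangle\langle\sigma|\otimes a,\qquad \sigma,\sigma'\in G^Y,\qquad a:\bigotimes_{x\in X}\C^{d_x(\sigma)}\to\bigotimes_{x\in X}\C^{d_x(\sigma')} .
\end{equation}
Here $X$ and $Y$ are finite, the $d_x$ with $x\in X$ depend only on spins in $Y$, and the $d_x$ with $x\notin X$ do not depend on the spins at which $\sigma$ and $\sigma'$ differ. These operators span a $*$-algebra, which is a union of finite-dimensional ones. Its closure is denoted $\widehat\caA^d$. For a constant family, $\widehat\caA^d=\caA^d\otimes\caS_V$. The operators with $\sigma=\sigma'$ generate the algebra of \emph{sections} $s\mapsto a(s)\in\caA^{d(s)}$, which carries the supremum norm.

We use three kinds of maps. In each formula, an operator \eqref{eq:elementary} is first written as a sum of such operators with sufficiently large $X$ and $Y$.

\emph{Controlled circuits.} A layer from $d$ to $d'$ consists of a partition of $\Z^2$ into blocks $B$ of bounded diameter and a local collection of unitaries $u_B(s):\bigotimes_{x\in B}\C^{d_x(s)}\to\bigotimes_{x\in B}\C^{d'_x(s)}$. It replaces $a$ in \eqref{eq:elementary} by $u_X(\sigma')\,a\,u_X(\sigma)^*$, where $X$ is a union of blocks and $u_X=\bigotimes_{B\subset X}u_B$. A \emph{controlled circuit} $W$ is a finite sequence of layers. It defines an isomorphism $\widehat W:\widehat\caA^d\to\widehat\caA^{d'}$, which acts on sections by isomorphisms $W(s):\caA^{d(s)}\to\caA^{d'(s)}$, called its \emph{fibres}. We call $W$ \emph{invariant} if all its families and gates are $G$-invariant functions of $s$.

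\emph{Translation of the spins.} If $d$ is invariant, $\lambda_g$ replaces $(\sigma',\sigma)$ by $(g\sigma',g\sigma)$. Invariant circuits commute with $\lambda$.

\emph{Phase automorphisms.} A local collection $\theta=(\theta_x(s))$ of phases multiplies \eqref{eq:elementary} by $\prod_x\theta_x(\sigma')/\theta_x(\sigma)$. Phase automorphisms fix all sections and commute with all controlled circuits, and $\lambda_g\theta\lambda_g^{-1}=g\theta$.

A composition of such maps that starts and ends at constant families is an isomorphism of spin systems of finite range.

\subsection{Chains of local functions}\label{sec:chains}

Let $K$ be an abelian group, written multiplicatively. Let $C_0(K),C_1(K),C_2(K)$ be the $G$-modules of local collections of $K$-valued functions indexed by the sites, bonds and plaquettes of $\Z^2$, with the cellular boundary $\partial$. A chain is \emph{constant} if it does not depend on $s$, and \emph{bounded} if it takes finitely many values. Put $D(K)=C_0(K)/\partial C_1(K)$.

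A function $\phi$ of finitely many spins is the product of its components
\[
\phi^Y(s)=\prod_{Z\subset Y}\phi(s^Z)^{(-1)^{|Y\setminus Z|}},\qquad Y\subset V\text{ finite}.
\]
The component $\phi^Y$ depends only on the spins in $Y$. It equals $1$ if one of these spins is $1$, or if $\phi$ does not depend on one of them. For $\theta\in C_0(K)$ and $Y\neq\emptyset$ we call $\theta^Y:=\prod_x\theta_x^Y$ a \emph{coefficient} of $\theta$.

\begin{lemma}\label{lem:complex}
\begin{enumerate}[label=(\roman*)]
\item The sequence
\[
1\to K\to C_2(K)\to C_1(K)\to C_0(K)\to D(K)\to1
\]
is exact, where $k\in K$ is sent to the chain equal to $k$ on every plaquette. A $0$-chain is a boundary if and only if all its coefficients are trivial. A bounded boundary that is trivial at $s=\one$ is the boundary of a bounded chain.
\item The modules $C_i(K)$, and their submodules of bounded chains, have trivial $G$-cohomology in positive degrees.
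\end{enumerate}
\end{lemma}

\begin{proof}
(i) Taking components commutes with $\partial$. The components with $Y=\emptyset$ form the complex of locally finite chains of the plane. Its homology is $K$ in degree two and trivial otherwise. For $Y\ne\emptyset$, the $Y$-component of a given chain is trivial unless $Y$ has bounded diameter, and then it is supported in a square of bounded size around $Y$. A square has the homology of a point. So the component is trivial if it is a $2$-cycle, and it is a boundary inside the square if it is a $1$-cycle or a $0$-chain with product one. Choose these primitives using a fixed chain contraction of the square. Only boundedly many of them meet each cell, so their product over $Y$ is a local chain. It is bounded if the given chain is.

(ii) Choose for each cell $z$ a spin $v(z)$ at bounded distance. Let $(\chi\phi)_z(s)$ equal $\phi_z(s)$ if $s_{v(z)}=1$, and $1$ otherwise. Then $\prod_g g\chi(g^{-1}\phi)=\phi$. A module whose identity map is the norm of a group endomorphism is a direct summand of an induced module, so its higher cohomology vanishes.
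\end{proof}

By (i), $D(U(1))$ is the group of phase automorphisms. The connecting homomorphisms now give
\[
\omega:H^1(G,D(U(1)))\stackrel{\sim}{\longrightarrow}H^4(G,U(1)),\qquad
\nu:\big(\partial C_1(\Q_+)\big)^G\to H^2(G,\Q_+).
\]
Explicitly, for an invariant boundary $n$ choose $j\in C_1(\Q_+)$ and $q_g\in C_2(\Q_+)$ with
\begin{equation}\label{eq:descent}
n=\partial j,\qquad gj/j=\partial q_g,\qquad\text{and put}\qquad c(g,h)=q_g\,(gq_h)\,q_{gh}^{-1}\in\Q_+ .
\end{equation}
Then $\nu(n)=[c]$. The homomorphism $\nu$ is trivial on boundaries of invariant chains, and in particular on constant $0$-chains.

A map of spin sets $\pi:V\to V'$ that moves positions by a bounded distance allows the substitution $s=s'\circ\pi$ in all local functions. This is an equivariant chain map and is the identity on $K$. Hence \emph{substitution preserves $\nu$ and $\omega$}. Enlarging the spin set is a special case.

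\begin{lemma}\label{lem:bounded}
Let $n$ be a bounded invariant boundary with $n(\one)=1$ and $\nu(n)=1$. Then $n$ is the boundary of a bounded invariant chain.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:complex}(i) we can take $j$ in \eqref{eq:descent} bounded, and each $q_g$ equal to a bounded chain times a constant chain $w_g$. Since $[c]=1$, we can rescale the $q_g$ by elements of $\Q_+$ so that $c=1$. Then $w_gw_hw_{gh}^{-1}$ is bounded. Multiplying over $h$ shows that $w_g^{|G|}$ is bounded, and so is $w_g$ because $\Q_+$ is torsion free. Thus $(q_g)$ is a cocycle of bounded chains, and $q_g=gq/q$ with $q$ bounded. The chain $j/\partial q$ is as required.
\end{proof}

We think of a $1$-chain with values in $\Q_+$ as a flow of dimension.

\begin{lemma}\label{lem:flow}
Let $d,d'$ be families.
\begin{enumerate}[label=(\roman*)]
\item If there is a controlled circuit from $d$ to $d'$, then $d'/d=\partial j$. If the circuit is invariant, $j$ can be taken invariant.
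\item If $d'/d=\partial j$ with $j$ bounded, then for some integer $N$ there is a controlled circuit from $Nd$ to $Nd'$ with four layers of gates on bonds. It is invariant if $d$ and $j$ are. Each gate fixes the product of the first basis vectors, and is the identity whenever $j=1$ on its bond.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For one layer, the product of $d'_x/d_x$ over each block is one. Route these ratios along fixed paths to one site of the block.

(ii) Split the bonds into four matchings. If the current dimensions at the ends of a bond are $a,b$ and the flow is $j$, apply $\C^a\otimes\C^b\cong\C^{ab}\cong\C^{a/j}\otimes\C^{bj}$, with both identifications lexicographic. All dimensions are integers if $N$ is the fourth power of the product of the numerators and denominators of the values of $j$.
\end{proof}

\subsection{Index for standard actions}

\begin{definition}
Let $d$ be an invariant family over $V$, let $W$ be a controlled circuit from $d$ to a constant family, and let $g\mapsto\theta_g\in D(U(1))$ be a $1$-cocycle. The action
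\[
\mu_g=\widehat W\,\theta_g\lambda_g\,\widehat W^{-1}
\]
is called \emph{standard}, with data $(V,d,\theta)$. The index of these data is $(\nu(d),\omega(\theta))$.
\end{definition}

Here $\nu(d)$ is defined because $d$ is a boundary by Lemma \ref{lem:flow}(i). Until Corollary \ref{cor:welldef}, a standard action is understood to come with chosen data.

The stack of two standard actions is standard with data $(V\sqcup V',dd',\theta\theta')$, so the index is multiplicative. If $\rho=\bigotimes_x\Ad_{u_x}$ is on-site and $v(x)$ is a spin at bounded distance from $x$, then
\begin{equation}\label{eq:absorb}
\text{the layer with gates }u_x(s_{v(x)})\text{ conjugates }\id\otimes\lambda\text{ to }\rho\otimes\lambda .
\end{equation}
Thus $\rho\otimes\lambda$ is standard with trivial index.

\subsection{Completeness}

\begin{proposition}\label{prop:strict}
Standard actions with the same index are strictly stably equivalent.
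\end{proposition}

\begin{proof}
Let $\mu,\mu'$ have data $(V,d,\theta)$ and $(V',d',\theta')$, and work over $V\sqcup V'$. The ratio of the families $d'\cdot d(\one)$ and $d\cdot d'(\one)$ satisfies the hypotheses of Lemma \ref{lem:bounded}. Lemma \ref{lem:flow} therefore gives an invariant circuit $Z$ from $Nd\cdot d'(\one)$ to $Nd'\cdot d(\one)$. Since $\omega$ is injective, $\theta'_g=\theta_g\,\phi/g\phi$ for some $\phi\in D(U(1))$. Hence $\phi\widehat Z$ conjugates $\theta\lambda$ to $\theta'\lambda$. It follows that the finite-range isomorphism $\widehat W'\phi\widehat Z\widehat W^{-1}$ conjugates $\mu\otimes\id\otimes\lambda^{V'}$ to $\mu'\otimes\id\otimes\lambda^V$.
\end{proof}

\subsection{Examples}\label{sec:examples}

\textbf{Arbitrary $\omega$.} For a cocycle $\theta$, the action $\theta_g\lambda_g$ on $\caS_V$ is a standard circuit symmetry of index $(1,\omega(\theta))$. We call it a \emph{phase action}. Since $\omega$ is surjective, all classes occur. The boundary symmetries of the group cohomology models are of this form \cite{EN}.

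\medskip\noindent
\textbf{Arbitrary $\nu$.} The following is a variant of the examples of \cite{SZJL}. Let $c$ be a normalized $\Q_+$-valued $2$-cocycle and put one spin on each plaquette. For the bond with plaquette $z$ on its left and $z'$ on its right, set
\[
j(s)=c(s_z^{-1}s_{z'},\,s_{z'}^{-1}),\qquad\text{and let}\qquad (q_g)_z(s)=c(s_z^{-1},g).
\]
The cocycle identity gives $gj/j=\partial q_g$ and $q_g(gq_h)q_{gh}^{-1}=c(g,h)$. So for suitable $N$, the family $d=N\partial j$ is invariant with $\nu(d)=[c]$, and Lemma \ref{lem:flow} gives a circuit $W^{-1}$ from $N$ to $d$. The standard action $E^c_g=\widehat W\lambda_g\widehat W^{-1}$ has index $([c],1)$.

It is a circuit symmetry. Indeed $E^c_g=\widehat T_g\lambda_g$, where $T_g(s)=W(s)W(g^{-1}s)^{-1}$. Since $j=1$ on uniform configurations, all gates of $T_g(\one)$ are identities. Colour the spins periodically with a large period. Let $T^i$ be obtained from $T_g$ by substituting $1$ for the spins of colour greater than $i$. Then $\widehat T^0=\id$, and $(\widehat T^{i-1})^{-1}\widehat T^i$ acts trivially outside neighbourhoods of the spins of colour $i$. The size of these neighbourhoods and the range of this QCA do not depend on the period. It therefore preserves the algebra of each neighbourhood, and is a single layer.

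Stacking the two kinds of example realizes every index.

\section{Index theory for quasi-local symmetries}\label{sec:quasi}

From now on $F$ is the spin set with one spin for each face of the grid of Section \ref{sec:cuts}. Families, circuits and chains on a coarse grained lattice are also regarded as objects on the original lattice, by placing each coarse site at a corner of its square. Moving all qudits of each square to that corner is an invariant layer. The classes $\nu$ and $\omega$ are always computed on the original lattice.

\subsection{Approximation of symmetries by standard actions}

\begin{proposition}\label{prop:approx}
Let $\alpha$ be an action on $\caA$. Suppose that each $\alpha_g$ differs by at most $\ep$ on every site from a circuit $\beta_g$ with at most $r$ layers and gates of diameter at most $r$. Then there are a grid and a standard action $\mu$ on $\caA\otimes\caS_F$ with
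\[
\alpha_g\otimes\lambda_g\approx\mu_g\qquad\text{for all }g .
\]
The grid spacing, the range of $\mu$ and all constants depend only on $G$ and $r$.
\end{proposition}

\begin{proof}
We first construct an invariant family $d$ and a controlled circuit $W$ from $d$ to $\caA$ such that
\begin{equation}\label{eq:frame}
\alpha_gW(s)\approx W(gs).
\end{equation}

\emph{Faces.} By inserting trivial layers we may assume that all $\beta_g$ use the same partitions. Assign each gate position to a face that it meets. Let $W_0(s)$ be the circuit that uses the gate of $\beta_{s_f}$ at the positions assigned to the face $f$. Put
\[
\Delta_g(s)=W_0(gs)^{-1}\alpha_gW_0(s),\qquad\text{so that}\qquad\Delta_{gh}(s)=\Delta_g(hs)\Delta_h(s).
\]
Take $R$ to be at least three times the sum over the layers of the largest gate diameter. Then $\Delta_g(s)$ is $(O(\ep),R)$-local, and
\begin{equation}\label{eq:dependence}
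\Delta_g(s)\approx\Delta_g(s')\text{ on }x\quad\text{if $s,s'$ agree on the faces within distance $R$ of $x$.}
\end{equation}
For the uniform configuration $k\one$ we have $\Delta_g(k\one)=\beta_{gk}^{-1}\alpha_g\beta_k\approx\id$. Hence every $\Delta_g(s)$ is a network map.

\emph{Edges.} For each edge $e$ choose an adjacent face $f(e)$. Given $s$, let $k=s_{f(e)}$ and $s_0=k^{-1}s$. By Lemma \ref{lem:cuts}(ii), $\Delta_k(s_0)$ carries the straight cut to a cut $\kappa_e(s)$. We make this choice for one configuration with given values on the two faces adjacent to $e$. By \eqref{eq:dependence} it is then valid for all such configurations. Since
\begin{equation}\label{eq:transport}
\Delta_g(s)=\Delta_{gk}(s_0)\Delta_k(s_0)^{-1},
\end{equation}
Lemma \ref{lem:cuts}(i) shows that $\Delta_g(s)$ carries $\kappa_e(s)$ to $\kappa_e(gs)$.

\emph{Vertices.} The algebra $\caP_p(\kappa(s))$ depends only on the spins of the four faces at $p$. By Lemma \ref{lem:cuts}(iii), its matrix size $d_p(s)$ is $G$-invariant. Choose a face $f(p)$ at $p$. For each pattern $s_0$ of the four spins with value $1$ at $f(p)$, choose any isomorphism $\iota_p(s_0):M_{d_p(s_0)}(\C)\to\caP_p(\kappa(s_0))$. For $k\ne1$, use Lemma \ref{lem:cuts}(iii) to choose an isomorphism $\iota_p(ks_0)$ onto $\caP_p(\kappa(ks_0))$ that is within $O(\ep)$ of $\Delta_k(s_0)\iota_p(s_0)$. The remaining spins are again irrelevant by \eqref{eq:dependence}. Now \eqref{eq:transport} shows that $\Delta_g(s)\iota_p(s)$ is within $O(\ep)$ of $\iota_p(gs)$ for all $s$ and $g$.

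Let $d$ equal $d_p$ at the vertices, one at the other network sites, and the size of $\caA_x$ off the network. The $\iota_p(s)$ and the identity off the network define an isomorphism $\iota(s):\caA^{d(s)}\to\caA$ with $\Delta_g(s)\iota(s)\approx\iota(gs)$. It is the fibre of a controlled circuit with two layers. The first splits the qudit at $p$ into $\caA_{K_p}$ and four factors of cuts, and the second reassembles each $\caA_{e_{[1,2]}}$ from its two factors. So $W=W_0\iota$ satisfies \eqref{eq:frame}.

\emph{Phases.} Let $\mu^0_g=\widehat W\lambda_g\widehat W^{-1}$ and $\Xi_g=(\alpha_g\otimes\lambda_g)(\mu^0_g)^{-1}$. This automorphism is $(O(\ep),O(1))$-local and fixes the scalar functions of $s$. It maps $a\in\caA$ to the section $\alpha_gW(g^{-1}s)W(s)^{-1}(a)$, so $\Xi_g\approx\id$ on $\caA$ by \eqref{eq:frame}. Lemma \ref{lem:diag} gives phase automorphisms $\theta_g\approx\Xi_g$ of range $O(1)$. From $\Xi_{gh}=\Xi_g\,\mu^0_g\Xi_h(\mu^0_g)^{-1}$ we get $\theta_g(g\theta_h)\theta_{gh}^{-1}\approx\id$. By Lemma \ref{lem:small}, this $2$-cocycle is the coboundary of a cochain $\chi_g\approx\id$ of range $O(1)$. Then $\theta/\chi$ is a cocycle, and $\mu_g=\theta_g\chi_g^{-1}\mu^0_g$ is the required standard action.
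\end{proof}

\begin{corollary}\label{cor:straight}
For every symmetry $\alpha$ there is a square sublattice $F$ such that $\alpha\otimes\lambda^F$ is conjugate to a standard action by a Hamiltonian evolution. If $\alpha$ is a circuit symmetry, $F$ can be chosen so that $\alpha\otimes\lambda^F$ is itself standard.
\end{corollary}

\begin{proof}
The second claim is Proposition \ref{prop:approx} with $\ep=0$. In general, coarse grain at scale $L$ and apply Lemma \ref{lem:trotter} and Proposition \ref{prop:approx}. We obtain a standard action of range $\ell=CL$ in the original lattice, where the integer $C$ does not depend on $L$. It differs from $\alpha\otimes\lambda^F$ by $O(L^{-\infty})$ on squares of side $\ell$. By (N2), the tails of $\alpha\otimes\lambda^F$ are bounded independently of $F$. For large $L$, Proposition \ref{prop:rigid} applies.
\end{proof}

\subsection{Stability of the index}

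\begin{proposition}\label{prop:stable}
A standard action that is stably equivalent to an on-site action has trivial index.
\end{proposition}

\begin{proof}
By \eqref{eq:absorb} we can absorb the ancillas into the standard action without changing its index. So assume that $\mu=\gamma\rho\gamma^{-1}$, where $\rho$ is on-site on $\caA$, the isomorphism $\gamma$ is quasi-local with $f$-tails, and $\mu=\widehat W\theta\lambda\widehat W^{-1}$ has data $(V,d,\theta)$. Inert ancillas added below are included in $\caA$, with $\gamma$ extended by the identity.

\emph{Step 1: passing to sparse spins.} Let $V'$ be a copy of $V$, and write $t,t'$ for the two configurations. The proof of Proposition \ref{prop:strict} gives an invariant circuit $Z$ from $Nd(t')$ to $Nd(t)$ and a phase automorphism $\phi(t,t')$ such that $\phi\widehat Z$ conjugates $\theta(t')\lambda$ to $\theta(t)\lambda$. These are now fixed.

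Coarse grain at a large scale $L$, put $\ep=L^2f(L)$, and take the grid with $R=20$ in the coarse lattice. Let $\pi:V'\to F$ send a spin to the face containing it, and substitute $t'=s\circ\pi$ with $s\in G^F$. Put $\tilde\theta(s)=\theta(s\circ\pi)$. Neither $d(s\circ\pi)$ nor $\tilde\theta$ depends on $t$, so we may count the spins in $V$ as ordinary qudits. This gives an invariant family $\tilde d$ over $F$, equal to a constant family times $d(s\circ\pi)$, and
\[
\nu(\tilde d)=\nu(d),\qquad\omega(\tilde\theta)=\omega(\theta).
\]
Let $J$ and $J'$ be the layers \eqref{eq:absorb} for $\rho$ and $\lambda^V$, with each site controlled by the spin of its face. Then
\[
\Phi=\widehat J'^{-1}\widehat Z^{-1}\phi^{-1}\widehat W^{-1}(\gamma\otimes\id)\widehat J:\ \caA\otimes\caS_F\to\widehat\caA^{\tilde d}
\]
satisfies
\begin{equation}\label{eq:Phi}
\Phi\lambda^F_g\Phi^{-1}=\tilde\theta_g\lambda^F_g .
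\end{equation}
Every factor of $\Phi$ acts fibrewise on sections over $G^F$. Thus $\Phi$ has fibres $\Phi_s:\caA\to\caA^{\tilde d(s)}$, and \eqref{eq:Phi} gives $\Phi_{gs}=\Phi_s$.

The fibre $\Phi_s$ is an on-site map, followed by $\gamma$, followed by a finite-range isomorphism that depends locally on $s\circ\pi$. In the original lattice, the range of this last map and the range of its dependence are independent of $L$. So for large $L$, in coarse units, $\Phi_s$ is $(O(\ep),2)$-local, and up to $O(\ep)$ its restriction to a site depends only on the faces within distance $3$. Also, $\tilde d_x$ depends only on the faces within distance $1$ of $x$. By invariance, $\tilde d_x(s)=\tilde d_x(\one)$ unless $x$ is adjacent to another face.

\emph{Step 2: fixing the dimensions along the edges.} For each site $x\in e_{[-2,5]}$, route the ratio $\tilde d_x(s)/\tilde d_x(\one)$ parallel to $e$ to the first site outside $e_{[-2,5]}$. This is a bounded invariant flow. Along $e$ it is supported on the two rows where the adjacent faces meet, and depends only on their spins. Compose $\Phi$ with the corresponding circuit of Lemma \ref{lem:flow}(ii) on the coarse lattice, and keep the notation $\Phi,\tilde d$. This preserves \eqref{eq:Phi} and $\nu(\tilde d)$. The new ancillas depend on $L$, which does not affect the estimates.

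Now $\tilde d_x(s)=\tilde d_x(\one)$ off the network and on all $e_i$. The fibres are $(O(\ep),6)$-local, and depend on the faces within distance $8$. Therefore
\[
\Delta(s)=\Phi_s\Phi_{\one}^{-1}:\caA^{\tilde d(\one)}\to\caA^{\tilde d(s)}
\]
is $(O(\ep),R)$-local, satisfies the analogue of \eqref{eq:dependence}, and obeys $\Delta(gs)=\Delta(s)$. It is the identity for uniform $s$, so it is a network map.

\emph{Step 3: the class $\nu$.} For each edge $e$ and each $G$-orbit of patterns of its two spins, pick a representative configuration $s$ and a cut that $\Delta(s)$ carries to the straight cut. Use this cut $\kappa_e(s)$ for the whole orbit. Likewise, for each vertex $p$ and each orbit of patterns of its four spins, use Lemma \ref{lem:cuts}(iii) to pick an isomorphism from $\caP_p(\kappa(s))$ onto the algebra $\caP_p$ of the straight cuts of $\caA^{\tilde d(s)}$, within $O(\ep)$ of $\Delta(s)$. Splitting along the cuts and then applying these isomorphisms defines an invariant two-layer circuit $U$ from $\tilde d(\one)$ to $\tilde d$, with $U(s)\approx\Delta(s)$. By Lemma \ref{lem:flow}(i), $\nu(d)=\nu(\tilde d)=1$.

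\emph{Step 4: the class $\omega$.} The automorphism $\Xi=(\Phi_{\one}\otimes\id)^{-1}\widehat U^{-1}\Phi$ of $\caA\otimes\caS_F$ fixes the scalar functions of $s$, and its fibres are $\approx\id$. Each spin controls only gates near its own face, so $\Xi$ is $(O(\ep),O(1))$-local in coarse units. By Lemma \ref{lem:diag}, $\Xi\approx\psi$ for a phase automorphism $\psi$ of range $O(1)$. Both $\widehat U$ and $\Phi_{\one}\otimes\id$ commute with $\lambda$ and with phases, so \eqref{eq:Phi} gives $\Xi\lambda_g\Xi^{-1}=\tilde\theta_g\lambda_g$. Hence the cocycle $\tilde\theta_g\,(g\psi)/\psi$ is $\approx\id$, and it has range $O(1)$. For large $L$ it is a coboundary by Lemma \ref{lem:small}. Thus $\omega(\theta)=\omega(\tilde\theta)=1$.
\end{proof}

\begin{corollary}\label{cor:welldef}
Stably equivalent standard actions have the same index, whatever data are chosen for them.
\end{corollary}

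\begin{proof}
Let $\mu,\mu'$ be stably equivalent, and take from Section \ref{sec:examples} a standard action $\mu''$ whose index is inverse to that of $\mu'$. By Proposition \ref{prop:strict}, $\mu'\otimes\mu''$ is stably equivalent to an on-site action. So is $\mu\otimes\mu''$, which therefore has trivial index.
\end{proof}

\subsection{Completeness}\label{sec:completeness}

\begin{definition}
The index of a symmetry is the index of any standard action stably equivalent to it.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Corollaries \ref{cor:straight} and \ref{cor:welldef} show that the index is defined and is constant on stable equivalence classes. Proposition \ref{prop:strict} gives the converse in (i). Together with the second claim of Corollary \ref{cor:straight}, it also gives (ii). Property (iii) holds for standard actions, hence in general, and (iv) was shown in Section \ref{sec:examples}. The last assertion follows from Corollary \ref{cor:straight}, since standard actions consist of QCAs.
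\end{proof}

We record a converse to theorems of Lieb--Schultz--Mattis type.

\begin{corollary}
If $\omega(\alpha)=1$, then for some on-site $\rho$ the symmetry $\alpha\otimes\rho$ preserves a state obtained from a pure product state by a Hamiltonian evolution.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:swap}, some $\alpha\otimes\rho$ is conjugate to some $E^c\otimes\rho'$ by a Hamiltonian evolution. After stacking both with $\lambda^{\Z^2}$, each site of $\rho'$ has an invariant vector. By Lemma \ref{lem:flow}(ii), $E^c$ preserves the state with all qudits in the first basis vector and all spins in the uniform superposition.
\end{proof}

\subsection{Relation to the indices defined by restriction}\label{sec:relation}

Let $\alpha$ be a circuit symmetry. Choose QCAs $\alpha^Y_g$ that agree with $\alpha_g$ deep inside a large square $Y$ and with the identity far outside it. Then $\Omega_{g,h}=\alpha^Y_g\alpha^Y_h(\alpha^Y_{gh})^{-1}$ is a one-dimensional QCA along the boundary of $Y$. Its GNVW index \cite{GNVW} is a $2$-cocycle, whose class $\nu'(\alpha)\in H^2(G,\Q_+)$ does not depend on the choices \cite{SZJL}. Further restrictions yield a class $\omega'(\alpha)\in H^4(G,U(1))$ \cite{KaSh}.

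We use only the following properties from \cite{KaSh,SZJL}. Both classes are multiplicative under stacking and invariant under strict stable equivalence. The boundary symmetries of the group cohomology models realize every value of $\omega'$.

\begin{proposition}\label{prop:nu}
For circuit symmetries, $\nu'=\nu^{\pm1}$, with the sign fixed by the orientation convention.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}(ii) it suffices to treat the two kinds of example in Section \ref{sec:examples}.

Consider a controlled circuit or phase automorphism of a spin system that acts only along the boundary of $Y$. Its GNVW index equals that of its fibre at $\one$. Indeed, substituting $1$ for the spins along half of the boundary gives a QCA that agrees with the original in one place and with this fibre in another, and the index can be computed locally at either place. For a phase action, restricting the phases and $\lambda$ to $Y$ makes $\Omega_{g,h}$ a phase automorphism along the boundary. So $\nu'=1$.

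For $E^c_g=\widehat T_g\lambda_g$, use the restriction obtained by replacing $T_g(s)$ with $T_g(s^Y)$ and translating only the spins in $Y$. The gates of $T_g$ move dimension according to the flow $gj/j=\partial q_g$. Hence $\Omega_{g,h}$ is a controlled circuit whose total flow is the boundary of
\[
q_g(s^Y)\,q_h\big((g^{-1}s)^Y\big)\,q_{gh}(s^Y)^{-1}.
\]
This chain equals $c(g,h)$ on the plaquettes of $Y$ and $1$ on the others. Away from the boundary of $Y$, the gates are identities or cancel in inverse pairs, which does not change the total flow. The remaining gates thus move a net dimension $c(g,h)$ through each cross-section of the boundary. This is the GNVW index of the fibre, so $\nu'(E^c)=[c]^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
By Theorem \ref{thm:main}, the strict stable equivalence classes of circuit symmetries form the group $H^2(G,\Q_+)\times H^4(G,U(1))$, and $(\nu',\omega')$ is a homomorphism on it. By Proposition \ref{prop:nu}, its kernel lies in the second factor. That factor contains the classes of all phase actions, so $\omega'$ maps it onto $H^4(G,U(1))$. A surjective endomorphism of a finite group is injective, so the kernel is trivial. Lemma \ref{lem:swap} provides the conjugating circuit.
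\end{proof}

\appendix

\section{Approximate phase automorphisms}

In this appendix $V$ has at most one spin per site. Let $D_r(K)$ consist of the elements of $D(K)$ whose coefficients $\theta^Y$ are trivial when $Y$ has diameter greater than $r$. We say that these have range $r$.

\begin{lemma}\label{lem:diag}
Let $\Xi$ be an $(O(\ep),r)$-local automorphism of $\caA\otimes\caS_V$ that fixes all scalar functions of $s$ and satisfies $\Xi\approx\id$ on $\caA$. Then $\Xi\approx\theta$ for some $\theta\in D_{2r}(U(1))$.
\end{lemma}

\begin{proof}
Let $\xi_{v,h}$ be the unitary that multiplies the spin $v$ by $h$. The unitary $\xi_{v,h}^*\Xi(\xi_{v,h})$ is nearly supported within distance $r$ of $v$. It commutes with all functions of $s$ and nearly commutes with each $\caA_x$. Twirling and normalizing give
\[
\Xi(\xi_{v,h})=\xi_{v,h}\,z_{v,h}+O(\ep),
\]
where $z_{v,h}$ is a $U(1)$-valued function of the spins within distance $r$ of $v$, and $z_{v,1}=1$.

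Give the move $s\to\xi_{v,h}s$ the weight $z_{v,h}(s)$. Two sequences of moves with the same endpoints have the same product of operators $\xi$, because $G$ acts freely on each spin. If the sequences have bounded length, applying $\Xi$ shows that their total weights agree up to $O(\ep)$.

Order $V$ lexicographically and put $\theta_v(s)=z_{v,s_v}(s^{\{w<v\}})$. If only finitely many spins differ from $1$, then $\prod_v\theta_v(s)$ is the weight of the sequence that builds $s$ from $\one$ in this order. We claim that
\[
\prod_v\theta_v(\xi_{w,h}s)/\theta_v(s)=z_{w,h}(s)+O(\ep).
\]
Both sides depend only on the spins within distance $2r$ of $w$, so we may set the others to $1$. The claim then compares two sequences of bounded length from $\one$ to $\xi_{w,h}s$, and follows. Thus $\Xi$ and $\theta$ nearly agree on the $\xi_{w,h}$, on the functions of $s_w$, and on each $\caA_x$. The algebra of one spin has dimension $|G|^2$, so $\Xi\approx\theta$.
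\end{proof}

\begin{lemma}\label{lem:small}
Let $k\ge1$, and let $\psi$ be a $k$-cocycle of $G$ with values in $D_r(U(1))$, all of them $\approx\id$. Then $\psi$ is the coboundary of a cochain with values in $D_r(U(1))$, all of them $\approx\id$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:complex}(i), the coefficients identify $D_r(K)$ with $\prod_YK^{(G\setminus\{1\})^Y}$, the product over nonempty $Y$ of diameter at most $r$. We have $(g\theta)^Y=\prod_{Y'\supset Y}(g\theta^{Y'})^Y$. So $G$ preserves $D_r(K)$, and acts by integer matrices that are independent of $K$ and have bounded absolute row sums.

Let $\theta\in D_r(U(1))$, and let $s$ differ from $\one$ only on a set of diameter at most $r$. Then $\theta$ multiplies the matrix unit $|s\rangle\langle\one|$ on a bounded neighbourhood of that set by $\prod_Y\theta^Y(s)$. It follows by inclusion--exclusion that $\theta\approx\id$ implies that all coefficients are $1+O(\ep)$. The converse is immediate.

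The principal arguments of the coefficients of $\psi$ therefore form a cochain in $D_r(\R)$ of size $O(\ep)$. The coefficients of its coboundary lie in $2\pi\Z$ and are $O(\ep)$, so they vanish. Averaging this real cocycle over its last argument gives, up to sign, a primitive of size $O(\ep)$. Its exponential is the required cochain.
\end{proof}

\section{Local rigidity of finite group actions}\label{app:rigidity}

\begin{proposition}\label{prop:rigid}
There is a universal $\delta_*>0$ with the following property. Let $\alpha$ be an action with $f$-tails, $f(r)=O(r^{-\infty})$, and let $\beta$ be an action of range $\ell$ on the same spin system. Suppose that $r^2f(r)\le\delta_*$ for $r\ge\ell$, and that $\norm{(\alpha_g-\beta_g)|_{\caA_Q}}\le\delta_*$ for all $g$ and all squares $Q$ of the coarse graining at scale $\ell$. Then $\tau\alpha\tau^{-1}=\beta$ for a Hamiltonian evolution $\tau$.
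\end{proposition}

We first linearize an automorphism that is locally close to the identity.

\begin{lemma}\label{lem:linear}
Let $\zeta$ be an $(O(\ep),2)$-local automorphism that differs from the identity by $O(\delta)$ on each site, with $\eta=\delta+\ep$ small. There are self-adjoint $h_x\in\caA_{x^{(2)}}$ of norm $O(\eta)$ such that
\[
\zeta(a)=a+i\sum_x[h_x,a]+O(\delta^2+\ep)\norm a
\]
for $a\in\caA_Y$, with a constant depending only on $|Y|$.
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to $O(\delta^2+\ep)$, and let $X$ have bounded size. By (N1)--(N3), $\zeta|_{\caA_X}$ is within $O(\ep)$ of a homomorphism $\phi:\caA_X\to\caA_{X^{(2)}}$ that is within $O(\eta)$ of the inclusion. The average of $\phi(u)u^*$ over the unitaries of $\caA_X$ is $1+O(\eta)$ and intertwines the inclusion with $\phi$. Its polar part $e^{ik_X}$ implements $\phi$. So $k_X\in\caA_{X^{(2)}}$ is self-adjoint, has norm $O(\eta)$, and satisfies $\zeta(a)\simeq a+i[k_X,a]$ on the unit ball of $\caA_X$.

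Let $E_Z$ be the normalized partial trace over $Z$. These maps are commuting contractions. Since $(1-E_x)k$ is the average of $[k,u]u^*$ over the unitaries of $\caA_x$,
\begin{equation}\label{eq:consistent}
(1-E_x)k_X\simeq(1-E_x)k_{\{x\}}\qquad\text{for }x\in X.
\end{equation}
Order $\Z^2$ lexicographically and put $h_x=E_{\{y<x\}}(1-E_x)k_{\{x\}}$. Take $X=Y^{(2)}$. Up to a scalar, $k_X$ is the sum of the terms $E_{\{y<x\}}(1-E_x)k_X$ over $x\in X^{(2)}$. For $x\in X$ the term is $\simeq h_x$. For $x\notin X$ and $y\in Y$, \eqref{eq:consistent} gives
\[
(1-E_y)(1-E_x)k_X\simeq(1-E_y)(1-E_x)k_{\{y\}}=0 .
\]
So this term is $\simeq$ its image under $E_Y$, which commutes with $\caA_Y$. Finally, $h_x$ itself commutes with $\caA_Y$ when $x\notin X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\emph{One step.} Coarse grain at scale $\ell$. Then $\beta$ has range one and $\alpha$ is $(\ep,1)$-local with $\ep=\ell^2f(\ell)$. Let $\delta$ bound their difference on single sites. Apply Lemma \ref{lem:linear} to $\zeta_g=\alpha_g\beta_g^{-1}$, and call the resulting derivation $H_g$. The identity $\zeta_{gh}=\zeta_g\,\beta_g\zeta_h\beta_g^{-1}$ gives
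\[
H_{gh}\simeq H_g+\beta_gH_h\beta_g^{-1}
\]
on the unit ball of the algebra of any set of bounded size. Averaging over $h$ yields $H_g\simeq H-\beta_gH\beta_g^{-1}$, where $H=|G|^{-1}\sum_hH_h$.

The local terms of $H$ are supported on $5\times5$ squares and have norm $O(\delta+\ep)$. Their exponentials form a circuit $\gamma$ with $25$ layers and range at most $100$, and $\gamma^{\pm1}\simeq\id\pm H$. Therefore
\[
\gamma\beta_g\gamma^{-1}\simeq(\id+H-\beta_gH\beta_g^{-1})\beta_g\simeq\zeta_g\beta_g=\alpha_g .
\]
The action $\gamma\beta\gamma^{-1}$ has range at most $\Lambda=201$. On squares of side $\Lambda$ it differs from $\alpha$ by at most $C(\delta^2+\ep)$, with $C$ universal.

\emph{Iteration.} Repeat this at the scales $\ell_k=\Lambda^k\ell$, with $\ep_k=\ell_k^2f(\ell_k)$. We obtain circuits $\gamma_k$ and errors satisfying $\delta_{k+1}\le C(\delta_k^2+\ep_k)$. If $\delta_*$ is small enough, induction gives $\delta_k=O(\delta_*)$ and $\delta_{k+1}\le\delta_k/2+C\ep_k$. So every step is allowed and $\delta_k\to0$. For any $n$ we eventually have $C\delta_k\le\Lambda^{-n}/2$, and then
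\[
\ell_{k+1}^n\delta_{k+1}\le\tfrac12\ell_k^n\delta_k+C\ell_{k+1}^n\ep_k .
\]
Hence $\delta_k+\ep_k=O(\ell_k^{-\infty})$.

As in \cite{RWW1,Bols}, we concatenate the corrections into a single evolution. Run the layers of $\gamma_k^{-1}$ during $[1-2^{-k},1-2^{-k-1}]$, with continuous profiles that vanish between layers. The terms used in this interval have diameter $O(\ell_k)$ and norm $O(2^k(\delta_k+\ep_k))=O(\ell_k^{-\infty})$. They therefore generate a Hamiltonian evolution $\tau$, which is the strong limit of $\tau_k=\gamma_0^{-1}\cdots\gamma_k^{-1}$. Since $\tau_k^{-1}\beta_g\tau_k\to\alpha_g$ strongly, we conclude that $\beta_g\tau=\tau\alpha_g$.
\end{proof}

\end{document}
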